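\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\la}{\lambda}
\newcommand{\e}{\epsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Self-similar and discretely self-similar solutions to the Navier-Stokes equations with arbitrary distributional data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bradshaw and Tsai proved that discretely self-similar data in $L^2_\loc(\R^3)$ give rise to discretely self-similar suitable weak solutions of the Navier-Stokes equations. We remove the integrability assumption. Every divergence free distribution that is self-similar or discretely self-similar is the initial value of a suitable weak solution with the same symmetry. On any prescribed closed invariant set near which the data is locally square integrable, the solution is in the energy class and attains the data strongly. If no such set is prescribed, there are infinitely many solutions that are smooth for $t>0$ and bounded by $C_0/\sqrt t$, where $C_0$ is an absolute constant. We also determine exactly when the solutions can be taken square integrable up to $t=0$; all data in $BMO^{-1}$ qualify. The proof combines a scaling invariant cascade of shear waves with a weighted energy estimate.
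\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem for the Navier-Stokes equations
\begin{equation}\label{NSE}
\partial_tv-\Delta v+v\cdot\nabla v+\nabla\pi=0,\qquad \nabla\cdot v=0,
\end{equation}
on $\R^3\times(0,\infty)$, with divergence free data $v_0$. For each $\sigma>0$, the map $v\mapsto\sigma v(\sigma x,\sigma^2t)$ takes solutions to solutions. A velocity field is self-similar (SS) if it is fixed by all of these maps, and discretely self-similar with factor $\la>1$ ($\la$-DSS) if it is fixed by the map with $\sigma=\la$.

We treat the two cases together. Let $\Gamma=\{\la^k:k\in\mathbb Z\}$ in the DSS case. In the SS case let $\Gamma=(0,\infty)$ and $\la=2$. A function or distribution $X$, which may be independent of $t$, has \emph{degree $d$} if
\[
X(\sigma x,\sigma^2t)=\sigma^dX(x,t)\qquad\text{for all }\sigma\in\Gamma .
\]
Thus $v$ and $v_0$ have degree $-1$ and $\pi$ has degree $-2$. In the similarity variables
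\begin{equation}\label{simvar}
y=\frac x{\sqrt t},\qquad s=\log t,\qquad r=|y|,
\end{equation}
the profile $t^{-d/2}X$ has period $2\log\la$ in $s$, and it is independent of $s$ in the SS case. An \emph{invariant set} is a relatively closed subset $\Sigma$ of $\R^3_*=\R^3\setminus\{0\}$ with $\sigma\Sigma=\Sigma$ for all $\sigma\in\Gamma$.

For data that is small in $BMO^{-1}$, SS and DSS solutions are provided by the theorem of Koch and Tataru \cite{KT}. The large data theory begins with Jia and \v Sver\'ak \cite{JS}, who treated SS data that is H\"older continuous on $\R^3_*$; see \cite{Tsai} for the first DSS results. Bradshaw and Tsai \cite{BT1} allowed any SS or DSS data in $L^3_w$. The theory then grew in two directions. One leads to the Besov spaces $\dot B^{3/p-1}_{p,\infty}$, for $p<6$ in \cite{BT3} and for all $p<\infty$ in the work of Albritton and Barker \cite{AB}. The other leads to $L^2_\loc$. This class was reached by Lemari\'e-Rieusset \cite{LR} for SS data and by Chae and Wolf \cite{CW} for DSS data. In \cite{BT}, Bradshaw and Tsai obtained, for DSS data in $L^2_\loc$, solutions that satisfy the classical local energy inequality and an explicit pressure formula. Another proof is in \cite{FL}. Recent work carries the theory to other dimensions \cite{AGKR,GLX,LMZ} and to coupled systems \cite{LT}. To our knowledge, $L^2_\loc$ and the Besov spaces with $p<\infty$ remain the largest classes of large data treated in $\R^3$. In particular, existence was not known for large SS or DSS data in $BMO^{-1}$.

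We use the following standard notion of solution \cite{CKN}.

\begin{definition}[Suitable weak solutions]
A distributional solution $(v,\pi)$ of \eqref{NSE} is suitable if, locally in $\R^3\times(0,\infty)$, we have $v\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $\pi\in L^{3/2}$, and if
\[
2\iint|\nabla v|^2\phi\le\iint|v|^2(\partial_t\phi+\Delta\phi)+\iint(|v|^2+2\pi)\,v\cdot\nabla\phi
\]
for all non-negative $\phi\in C_c^\infty(\R^3\times(0,\infty))$. We take $v$ weakly continuous in $t>0$.
\end{definition}

Our main result requires nothing of the data beyond its symmetry.

\begin{theorem}\label{main}
Let $v_0\in\mathcal D'(\R^3)$ be divergence free and SS or $\la$-DSS. Let $\Sigma$ be an invariant set, possibly empty, such that $v_0\in L^2_\loc$ in an open neighborhood of $\Sigma$. Then \eqref{NSE} has a suitable weak solution $(v,\pi)$, with the same symmetry as $v_0$, for which the following hold.
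\begin{enumerate}
\item $v(t)\to v_0$ in $\mathcal D'(\R^3)$ as $t\to0^+$.
\item For all $R,T>0$, writing $\Sigma_R=\Sigma\cap B_R$,
\[
v\in L^\infty(0,T;L^2(\Sigma_R)),\quad\nabla v\in L^2(\Sigma_R\times(0,T)),\quad\lim_{t\to0^+}\norm{v(t)-v_0}_{L^2(\Sigma_R)}=0 .
\]
\item With $K_{ij}=\partial_i\partial_j(4\pi|x|)^{-1}$, the pressure is
\begin{equation}\label{pressure}
\pi(x,t)=-\tfrac13|v(x,t)|^2+\mathrm{p.v.}\!\int\big[K_{ij}(x-x')-1_{|x'|>\sqrt t}\,K_{ij}(x')\big](v_iv_j)(x',t)\,dx' .
\end{equation}
If $\Sigma=\R^3_*$, the subtracted kernel can be omitted, and then $\pi\in L^{3/2}_\loc(\R^3\times[0,\infty))$.
\item If $\Sigma=\emptyset$, there are infinitely many such solutions that are smooth on $\R^3\times(0,\infty)$ and satisfy $|v(x,t)|\le C_0/\sqrt t$, where $C_0$ is an absolute constant.
\end{enumerate}
\end{theorem}

The usual weak formulation of the Cauchy problem asks that $v$ be a divergence free field in $L^2_\loc(\R^3\times[0,\infty))$ with
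\begin{equation}\label{weak}
\langle v_0,\phi(0)\rangle+\int_0^\infty\!\!\int\big(v\cdot(\partial_t\phi+\Delta\phi)+v\otimes v:\nabla\phi\big)\,dx\,dt=0
\end{equation}
for all divergence free $\phi\in C_c^\infty(\R^3\times[0,\infty))$. Our second result says that the solutions can be taken in this class whenever it contains any solution at all.

\begin{theorem}\label{trace}
For $v_0$ and $\Sigma$ as in Theorem \ref{main}, the following are equivalent.
\begin{enumerate}
\item[(a)] $v_0=\div F+\nabla p$ for a symmetric tensor $F\in L^1_\loc(\R^3)$ and a distribution $p$.
\item[(b)] Some $v\in L^2_\loc(\R^3\times[0,\infty))$, not necessarily SS or DSS, solves \eqref{weak}.
\item[(c)] The solutions of Theorem \ref{main} can be chosen to lie in $L^2_\loc(\R^3\times[0,\infty))$ and to solve \eqref{weak}.
\end{enumerate}
\end{theorem}

\noindent\emph{Comments on Theorems \ref{main} and \ref{trace}}
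\begin{enumerate}
\item The case $\Sigma=\R^3_*$ of Theorem \ref{main} is the main theorem of \cite{BT}, which our proof does not use. The hypothesis on $\Sigma$ is essentially necessary: items 1 and 2 force $v_0\in L^2_\loc$ in the interior of $\Sigma$.

\item Condition (a) holds if $v_0\in W^{-1,q}_\loc$ for some $q>1$. Indeed, if $\Delta\varpi=v_0$, then $\varpi\in W^{1,q}_\loc$ and
\begin{equation}\label{korn}
v_0=\div(\nabla\varpi+\nabla\varpi^T)-\nabla\div\varpi .
\end{equation}
This covers $BMO^{-1}$, $L^1_\loc$ and measures, with no restriction on size. An example outside the earlier classes is the velocity induced by a vortex filament of large circulation made of two rays that meet at the origin. For this example $\Sigma$ can be the complement of arbitrarily thin cones around the rays.

\item Item 4 applies to $v_0=0$. So there are non-zero SS solutions of \eqref{weak} with zero data and smooth bounded profiles. This non-uniqueness occurs outside the energy class, unlike that of \cite{HWY}.

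\item Off $\Sigma$, our solutions carry oscillations that enter from infinite frequency at $t=0$, and we claim only weak attainment of the data there. We do not obtain smoothness and item 2 with $\Sigma=\R^3_*$ for the same DSS solution; that is a large data regularity problem, which we leave open. For data in $BMO^{-1}$ we do not prove the Carleson bound of \cite{KT}.

\item The cascade mechanism is not ours. Coiculescu and Palasek \cite{CP} introduced decaying waves whose averaged stress cancels a lower frequency field, together with the use of symmetric potentials and shrinking supports. Cheskidov, Dai and Palasek \cite{CDP} built a complete inverse cascade issuing from smooth data. The closest precedent for item 4 is the work of Cheskidov and Hou \cite{CH}, who obtain global solutions, smooth for $t>0$, from arbitrary distributions on the torus. These constructions use periodic waves and do not give SS or DSS solutions. The new points here are waves that respect the scaling, the solution of the resulting stationary or periodic problem, and the coupling with a large energy class solution. The decomposition of stresses goes back to Nash \cite{Nash}, and our waves are relatives of the Mikado flows of \cite{DS}. The fixed point argument for the drift in \S\ref{sec.final} follows an idea of \cite{CW,FL}.
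\end{enumerate}

The proof has four steps. In \S\ref{sec.data} we split $v_0$ into a square integrable part and the projected divergence of a stress supported away from $\Sigma$. In \S\ref{sec.cascade} we build an approximate solution in which, shortly after $t=0$, the stress is cancelled by waves and the square integrable part by an external force. The phases of the waves are angles around fixed axes, so they are invariant under dilations. In \S\ref{sec.forced} we correct this field to an exact smooth solution of the forced equations. The waves are large, but they occupy widely separated layers $r\approx N_k$, and a weight that grows by a fixed factor across each layer controls them. In \S\ref{sec.final} the same weight gives an energy estimate with which we remove the force.

We write $(\div H)_i=\partial_jH_{ij}$, $\PP$ for the Leray projection, $\RR_i$ for the Riesz transforms, and $\Lambda=\{1\le|x|\le\la\}$. We use the fact that $\RR_i$ is bounded on $L^p(\kappa\,dx)$ for $\kappa\in A_p$, with a norm controlled by $p$ and the $A_p$ constant \cite[Ch.~V]{Stein}. The parameters are chosen in this order: absolute constants $\delta$ and $M$, the decomposition of the data, a large $L$, a small $\e$, and the frequencies $N_1,N_2,\dots$.

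\section{Decomposition of SS and DSS data}\label{sec.data}

In this section we reduce the data to two series of smooth terms. For time independent fields, ``smooth'' means smooth on $\R^3_*$.

Let $d\sigma$ be Haar measure on $\Gamma$, and fix $\psi\in C_c^\infty(\R^3_*)$ with $\int_\Gamma\psi(\sigma x)\,d\sigma=1$. For $d\in\{0,-1\}$ and a distribution $X$ with compact support in $\R^3_*$, put
\[
\Pi_dX=\int_\Gamma\sigma^{-d}X(\sigma\,\cdot)\,d\sigma .
\]
This is a distribution of degree $d$ on $\R^3$, and $\nabla\Pi_0=\Pi_{-1}\nabla$. No non-zero distribution supported at the origin has degree $d$. Hence every $X$ of degree $d$ equals $\Pi_d(\psi X)$, that is,
\begin{equation}\label{pairing}
\langle X,\zeta\rangle=\int_\Gamma\sigma^{3+d}\langle X,\psi\,\zeta(\sigma\,\cdot)\rangle\,d\sigma .
\end{equation}
The right side converges whenever $|\nabla^j\zeta|\le C_j(1+|x|)^{-4-d-j}$ for all $j$. So $\PP$ is defined by duality on fields of degree $-1$. It fixes divergence free fields and annihilates gradients of distributions of degree $0$. It is pseudolocal and bounded on $L^2((1+|x|)^{-2}dx)$, so it preserves smooth fields of degree $-1$ and $L^2_\loc$ fields of degree $-1$. With a standard mollifier $\eta_\varepsilon$, the smooth fields $\Pi_d(\eta_\varepsilon*(\psi X))$ have degree $d$ and tend to $X$.

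\begin{lemma}\label{split}
For $v_0$ and $\Sigma$ as in Theorem \ref{main}, we can write
\[
v_0=\PP\div F+\curl A,
\]
where $F$ and $A$ have degree $0$, $F$ is a symmetric tensor distribution whose support in $\R^3_*$ is disjoint from $\Sigma$, and $A,\curl A\in L^2_\loc$. If $\Sigma=\emptyset$ we can take $A=0$. If condition (a) of Theorem \ref{trace} holds, we can take $F\in L^1_\loc$.
\end{lemma}

\begin{proof}
Since $\R^3_*/\Gamma$ is compact, there is a smooth $\chi$ of degree $0$ that vanishes near $\Sigma$ and for which $(1-\chi)v_0\in L^2_\loc(\R^3_*)$. Take $\chi=1$ if $\Sigma=\emptyset$. Let $\psi_0=\chi\psi$, and let $\psi_1\in C_c^\infty(\R^3_*\setminus\Sigma)$ equal $1$ near $\supp\psi_0$. Write
\[
\psi_0v_0=\div(\psi_0F^0)+\nabla(\psi_0p)+X .
\]
In general we take $F^0=0$, $p=0$ and $X=\psi_0v_0$. Under (a) we let $F^0$ and $p$ be the tensor and the distribution given there, so that $X=-F^0\nabla\psi_0-p\nabla\psi_0$. In that case $F^0\in W^{-1,q}_\loc$ for $1<q<3/2$ and $\Delta p=-\div\div F^0$. Hence $p\in W^{-1,q}_\loc$ and $X\in W^{-1,q}$.

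The symmetric tensor
\[
\mathcal NX=\nabla\Delta^{-1}X+(\nabla\Delta^{-1}X)^T-(\Delta^{-1}\div X)I
\]
has divergence $X$ and is smooth off $\supp X$. Under (a) it lies in $L^q_\loc$. Put $F=\Pi_0(\psi_0F^0+\psi_1\mathcal NX)$. Then $\div F$ is the sum of $\chi v_0$, a gradient, and a smooth field of degree $-1$. Therefore $a=v_0-\PP\div F$ is a divergence free $L^2_\loc$ field of degree $-1$. Set
\[
A(x)=\int_0^1\sigma\,a(\sigma x)\times x\,d\sigma
\]
(Lebesgue measure). This converges in $L^2_\loc$. Since $\curl(a\times x)=2a+x\cdot\nabla a$, we have $\curl A=a$.

If $\Sigma=\emptyset$, then $a$ is smooth. The field $g(x)=\int_0^1\sigma^3a(\sigma x)\,d\sigma$ is smooth and divergence free, and $\div(x\otimes g+g\otimes x)=(x\cdot\nabla+4)g=a$. We add $x\otimes g+g\otimes x$ to $F$ and take $A=0$.
\end{proof}

The waves will have amplitude comparable to the square root of the stress they cancel. We therefore measure stresses with a gauge that barely notices square roots. Let
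\[
h(\alpha)=\frac1{1+\log_+(1/\alpha)},\quad h(0)=0,\qquad\norm X_*=\int_\Lambda h(|X|)\,dx .
\]
The function $h$ is continuous and non-decreasing, and
\begin{equation}\label{gauge}
h(\sqrt\alpha)\le2h(\alpha),\qquad h(c\alpha)\le(1+\log c)h(\alpha)\ \ (c\ge1),\qquad\min(\alpha,1)\le h(\alpha)\le1 .
\end{equation}
In particular $\norm{X_1+\dots+X_j}_*\le(1+\log j)\sum_i\norm{X_i}_*$.

\begin{lemma}\label{series}
Let $F$ and $A$ be as in Lemma \ref{split}, and let $M>0$.
\begin{enumerate}
\item[(i)] $A=\sum_{k\ge1}A_k$, where each $A_k$ is smooth of degree $0$ and $g_k=|A_k|+|x||\curl A_k|$ satisfies $\norm{g_k}_{L^2(\Lambda)}\le e^{-Mk}$ for $k\ge2$. If $A=0$, all $A_k$ vanish.
\item[(ii)] There are smooth symmetric tensors $G_n$ of degree $0$, supported in one invariant set $E_0$ disjoint from $\Sigma$, such that $|G_n|\le1$, $\norm{G_n}_*\to0$, and $F_n=G_1+\dots+G_n\to F$ in $\mathcal D'(\R^3_*)$. If $F\in L^1_\loc$, we can arrange that $\sum_n\norm{G_n}_*<\infty$.
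\end{enumerate}
\end{lemma}

\begin{proof}
The mollifications of $A$ and their curls converge in $L^2(\Lambda)$. Differences along a rapidly convergent sequence give (i).

For (ii), let $F^{(0)}=0$ and let $F^{(i)}\to F$ be mollifications, all supported in one set $E_0$. In general it suffices to cut each $D_i=F^{(i+1)}-F^{(i)}$ into finitely many equal parts of size at most $1/(i+1)$.

If $F\in L^1_\loc$, choose the $F^{(i)}$ so that $\sum_i(\norm{D_i}_*+\norm{D_i}_{L^1(\Lambda)})<\infty$. Let $\chi_0=1$. For $l\ge1$, let $\chi_l:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,l-\frac12]$ and to $1$ on $[l,\infty)$. Then $\sum_l\chi_l(\alpha)\ge\max(1,\alpha)$. Cut $D=D_i$ into the finitely many non-zero pieces
\[
D^l=D\,\chi_l(|D|)\Big/\sum_{l'}\chi_{l'}(|D|).
\]
These are smooth, $|D^l|\le\min(1,|D|)$, and $D^l$ vanishes where $|D|\le l-1$. Thus $\sum_l\norm{D^l}_*\le2\norm D_*+\norm D_{L^1(\Lambda)}$. Listing all the pieces in order, and padding with zeros if necessary, gives $G_n$. The partial sums converge to $F$ in $L^1(\Lambda)$.
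\end{proof}

\section{A scaling invariant cascade}\label{sec.cascade}

The goal of this section is an approximate solution with data $v_0$ whose error is small and subcritical. Let
\[
e_N(x,t)=\exp\Big(-\frac{N^2t}{2|x|^2}\Big),\qquad\text{so that}\quad|x|^{-j}e_N\le C_j(|x|+N\sqrt t)^{-j}.
\]

\subsection{A single wave}

The six unit vectors parallel to $(1,\pm1,0)$, $(1,0,\pm1)$ and $(0,1,\pm1)$ give a basis $\xi_j\otimes\xi_j$ of the symmetric matrices, and the sum of this basis is $2I$. Let $\xi_7,\dots,\xi_{12}$ be a rotated copy, chosen so that the twelve axes $\R\xi_j$ are distinct. Choose smooth $0$-homogeneous functions $\beta_1=\dots=\beta_6$ and $\beta_7=\dots=\beta_{12}$ with $\beta_1^2+\beta_7^2=1$, such that $\beta_j$ vanishes in a conical neighborhood of $\R\xi_j$. Then there are linear forms $c_j$ such that
\begin{equation}\label{nash}
T+pI=\sum_{j=1}^{12}\beta_j(x)^2\big(\tfrac p2+c_j(T)\big)\,\xi_j\otimes\xi_j
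\end{equation}
for every symmetric matrix $T$ and every $p\in\R$.

Let $\delta\in(0,\frac12)$ be fixed below. By rescaling a fixed bump, choose a smooth $2\pi$-periodic function $\Theta_0$ with mean zero, supported in a periodic set $I_\delta$ that meets each period in an interval of length $2\pi\delta$, such that $(\Theta_0'')^2$ has mean $2$ and $|\Theta_0''|\le C\delta^{-1/2}$. Let $\Theta(\vartheta,\tau)$ solve $\partial_\tau\Theta=\Theta''$ with data $\Theta_0$, where primes denote $\partial_\vartheta$. If $\bar g(\tau)$ is the mean of $(\Theta''')^2$, the energy identity for $\Theta''$ gives
\begin{equation}\label{normal}
\int_0^\infty\bar g=1,\qquad\int_\tau^\infty\bar g\le e^{-2\tau}.
\end{equation}

Fix $\xi=\xi_j$. Let $\varrho$ be the distance to the axis $\R\xi$, let $\theta$ be the angle around it, and let $\nu=\varrho\nabla\theta$. Then $\xi$ and $\nu$ are orthonormal, and $\varrho\le|x|\le C\varrho$ on $\supp\beta_j$.

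\begin{lemma}\label{wave}
Let $a$ be a smooth function of degree $0$ supported in $\supp\beta_j$, and let $N\in\mathbb N$. There are symmetric tensors $S,R$ of degree $0$ and a tensor $H$ of degree $-2$, all supported in $\supp a$, such that $W=\div S$ is divergence free and
\begin{equation}\label{waveeq}
(\partial_t-\Delta)(W+\div R)+\div(W\otimes W)=\div H,\qquad R(\cdot,0)=a^2\xi\otimes\xi .
\end{equation}
With $C$ absolute, $C_\delta$ depending only on $\delta$, and $C_a$ independent of $N$, they satisfy
\begin{gather*}
|S|+N^{-1}|x||W|\le(C_\delta|a|+C_a/N)e_N,\qquad|S(\cdot,0)|\le(C\delta^{-1/2}|a|+C_a/N)1_{I_\delta}(N\theta),\\
|R|\le a^2e_N,\qquad|x||\nabla R|+|x|^2|\nabla^2R|\le C_ae_N,\\
|H|\le C_aN|x|^{-2}e_N,\qquad|\partial_tS|+|\partial_tR|\le C_aN^2|x|^{-2}.
\end{gather*}
\end{lemma}

\begin{proof}
Put $\tau=N^2t/\varrho^2$, and evaluate all profiles at $(N\theta,\tau)$. Write $\OO(i)$ for a finite sum of terms $N^{i'}c(x)g(N\theta,\tau)$ with $i'\le i$. Here each $c$ is a smooth tensor supported in $\supp a$, the $c$'s have a common degree $d$, each $g$ is $2\pi$-periodic in its first variable, and all derivatives of $g$ are $O(e^{-\alpha\tau})$ for every $\alpha<1$. Neither $c$ nor $g$ depends on $N$. Such a sum is bounded by $C_aN^i|x|^de_N$. Moreover,
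\[
\nabla(cg)=N\varrho^{-1}cg'\,\nu+\OO(0),\qquad\partial_t(cg)=N^2\varrho^{-2}c\,\partial_\tau g .
\]

Define
\[
\Psi=\curl\big(N^{-2}\varrho^2a\,\Theta\;\xi\times\nu\big),\qquad S=\nabla\Psi+\nabla\Psi^T,\qquad R=a^2\,\xi\otimes\xi\int_\tau^\infty\bar g .
\]
Then $W=\Delta\Psi$ is divergence free. Since $\nu\times(\xi\times\nu)=\xi$,
\begin{equation}\label{leading}
S=a\Theta''(\xi\otimes\nu+\nu\otimes\xi)+\OO(-1),\qquad W=N\varrho^{-1}a\Theta'''\xi+\OO(0).
\end{equation}
The heat equation for $\Theta$ shows that $(\partial_t-\Delta)S=\OO(1)$. The profile of $R$ does not depend on $\vartheta$, so all spatial derivatives of $R$ are $\OO(0)$.

Write $(\Theta''')^2=\bar g+g_1'$, with $g_1$ periodic and of mean zero, and let
\[
Q=\curl\big(N\varrho^{-1}a^2g_1\,\xi\times\nu\big)=N^2\varrho^{-2}a^2g_1'\,\xi+\OO(1).
\]
Since $\partial_tR=-N^2\varrho^{-2}a^2\bar g\,\xi\otimes\xi$, we get $W\otimes W+\partial_tR-\xi\otimes Q=\OO(1)$. Also $\div(\xi\otimes Q)=\xi\div Q=0$. Hence \eqref{waveeq} holds with
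\[
H=(\partial_t-\Delta)S-\Delta R+W\otimes W+\partial_tR-\xi\otimes Q=\OO(1).
\]
The stated bounds follow from \eqref{normal}, \eqref{leading}, and the fact that $\Psi(\cdot,0)$ is supported where $N\theta\in I_\delta$.
\end{proof}

\subsection{Superposition of waves}

Given frequencies $N_k$, and with $A_k$ from Lemma \ref{series}, define
\begin{gather*}
b=\sum_k\frac{N_k}{|x|}e_{N_k},\qquad Y_k=\curl\big(e^{-N_k^2t/|x|^2}A_k\big),\qquad f_k=\partial_tY_k,\\
Y=\sum_kY_k,\qquad f=\sum_kf_k .
\end{gather*}
The field $f$ is the force that cancels $\curl A$.

\begin{proposition}\label{cascade}
Let $0<\e<1$ and $N_*\ge2$. There are integers $N_1\ge N_*$ and $N_{k+1}\ge N_k^2$, an invariant set $E$ disjoint from $\Sigma$, continuous divergence free fields $V,Z$ of degree $-1$, and a tensor $H$ of degree $-2$, with the following properties.
\begin{enumerate}
\item[(i)] $|V|\le Cb$ with $C$ absolute, and
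\[
|Z|\le\e\,t^{-1/2}(1+r)^{-3/4},\qquad|H|\le\e\,t^{-1}(1+r)^{-3/4}.
\]
Outside $E$ we have $V=0$ and $H=-\nabla Y$.
\item[(ii)] For every $t_0>0$, $f$ and all its derivatives are bounded on $t\ge t_0$, and the equation
\[
(\partial_t-\Delta)(V+Z)+\PP\div(V\otimes V)=\PP\div H+f
\]
holds on $t\ge t_0$ in Duhamel form.
\item[(iii)] $V(t)+Z(t)\to v_0$ in $\mathcal D'(\R^3)$ as $t\to0^+$. If $O$ is open with compact closure in $\R^3_*\setminus E$, then $Z(t)\to v_0$ in $L^2(O)$, and for every $T$ we have $Z\in L^\infty(0,T;L^2(O))$ and $\nabla Z,\nabla Y\in L^2(O\times(0,T))$.
\item[(iv)] If $F\in L^1_\loc$, then $V\in L^2_\loc(\R^3\times[0,\infty))$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: The amplitudes.} Choose smooth $\chi_n:\R^3_*\to[0,1]$ of degree $0$, all supported in one invariant set $E$ disjoint from $\Sigma$, with $\chi_1=1$ on $E_0$ and $\chi_{n+1}=1$ on $\supp\chi_n$. If $\Sigma=\emptyset$, take $\chi_n=1$.

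Round $n$ consists of the indices $k=12(n-1)+j$ with $1\le j\le12$. Let $T_1=G_1$. Suppose $T_n$ is smooth, symmetric, of degree $0$, and supported where $\chi_n=1$. Put
\[
p_n=C\big(|T_n|^2+\exp(-2^{n+1})\big)^{1/2},\qquad a_k=\chi_n\beta_j\big(\tfrac12p_n+c_j(T_n)\big)^{1/2},
\]
where the absolute constant $C$ makes the last bracket positive. For the indices $k$ of round $n$ in turn, choose $N_k$ large, and let $S_k,R_k,W_k,H_k$ be given by Lemma \ref{wave} for $a_k$, $\xi_j$ and $N_k$. By \eqref{nash},
\begin{equation}\label{round}
\sum_{\text{round }n}R_k(\cdot,0)=T_n+\chi_n^2p_nI .
\end{equation}
The next round must cancel the initial values of these waves, so we define
\begin{equation}\label{next}
T_{n+1}=G_{n+1}-\sum_{\text{round }n}S_k(\cdot,0).
\end{equation}

Below, $C_k$ denotes a constant determined by $a_i,A_i$ for $i\le k$ and $N_i$ for $i<k$. Only finitely many such constants occur for each $k$. Besides the conditions in the statement, we require that each of them satisfies
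\begin{equation}\label{Nk}
C_kN_k^{-1/4}\le2^{-k-2}\e .
\end{equation}
Now $1_{I_\delta}(N\theta)\to\delta$ weakly-$*$ in $L^\infty$ as $N\to\infty$. By Lemma \ref{wave} and \eqref{gauge}, we can therefore also require
\[
\norm{S_k(\cdot,0)}_*\le C\delta\log(1/\delta)\norm{a_k}_*+2^{-k}.
\]
Since $a_k^2\le C(|T_n|+\exp(-2^n))$, \eqref{gauge} gives $\norm{a_k}_*\le C(\norm{T_n}_*+2^{-n}|\Lambda|)$. We fix the absolute constant $\delta$ so small that \eqref{next} yields
\[
\norm{T_{n+1}}_*\le\tfrac12\norm{T_n}_*+C\norm{G_{n+1}}_*+C(\la)2^{-n}.
\]
We also have $\sup|T_{n+1}|\le C(1+\sup|T_n|)^{1/2}$. So $T_n$ and $a_k$ are bounded by an absolute constant, and by \eqref{gauge}
\begin{equation}\label{small}
\norm{T_n}_{L^1(\Lambda)}\to0,\qquad\norm{a_k}_{L^2(\Lambda)}\to0,\qquad\sum_k\norm{a_k}_{L^2(\Lambda)}^2<\infty\ \text{ if }F\in L^1_\loc .
\end{equation}

\emph{Step 2: The equation.} Set
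\[
V=\sum_kW_k,\qquad Z=Y+\sum_k\PP\div R_k,\qquad H=\sum_kH_k+\sum_{i\ne k}W_i\otimes W_k-\nabla Y .
\]
Then $|V|\le Cb$. We have $|\nabla^jY_k|\le C_k|x|^{-1-j}e_{N_k}$ for $j=0,1$. Assigning each cross term to its larger index, we find
\[
|H|\le\sum_kC_kN_k|x|^{-2}e_{N_k}\le t^{-1}\sum_kC_k(r+N_k)^{-1}.
\]
If $|\nabla^jX|\le(|x|+l)^{-1-j}$ for $j=0,1$, then $|\PP X|\le C(|x|+l)^{-1}$, as one sees by splitting the singular integral at distance $(|x|+l)/2$ from $x$. With $l=N_k\sqrt t$ this gives
\[
|Z|\le t^{-1/2}\sum_kC_k(r+N_k)^{-1}.
\]
Since $(r+N)^{-1}\le N^{-1/4}(1+r)^{-3/4}$, (i) follows from \eqref{Nk}.

On $t\ge t_0$, each derivative of $f_k$ is bounded by $C(t_0)/N_k$ times a constant determined by $A_k$ and the order. We include among the $C_k$ the constants for orders up to $k$. Then every derivative of $\sum f_k$ converges uniformly on $t\ge t_0$. The Duhamel formula holds for partial sums by \eqref{waveeq}, and it passes to the limit by dominated convergence. This proves (ii).

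Lemma \ref{wave} gives $\int_0^\infty|W_k|^2\,dt\le Ca_k^2+C4^{-k}$. The cross terms are bounded by $t^{-1}(1+r)^{-3/4}$, which is locally integrable up to $t=0$. So (iv) follows from \eqref{small} and scaling.

\emph{Step 3: The initial value.} Let $X_k=S_k+R_k$ and $\mathcal F(t)=\sum_kX_k(\cdot,t)$, so that
\[
V+Z=\PP\div\mathcal F+Y .
\]
Fix a compact subset of $\R^3_*$. For small $t$, let $k$ be the index with $(N_kN_{k+1})^{-1}<t\le(N_{k-1}N_k)^{-1}$, and let $n$ be its round. On the compact set, as $t\to0$,
\[
\sum_{i<k}|X_i(t)-X_i(0)|\lesssim\frac{C_k}{N_k}\to0,\qquad\sum_{i>k}|X_i(t)|\lesssim\sum_{i>k}e^{-cN_i/N_{i-1}}\to0 .
\]
The twelve terms of round $n$ tend to $0$ in $L^1_\loc(\R^3_*)$, uniformly in time, by \eqref{small}. By \eqref{round} and \eqref{next}, the sum of $X_i(0)$ over the rounds before $n$ is $F_n-T_n$ plus a scalar multiple of $I$. Writing $^\circ$ for the trace free part, we conclude that $\mathcal F^\circ(t)\to F^\circ$ in $\mathcal D'(\R^3_*)$.

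Also, $\mathcal F(t)$ is bounded on $\supp\psi$, uniformly for $t$ away from $0$. By the Banach-Steinhaus theorem there is a $j_0$ such that $|\langle\mathcal F^\circ(t),\psi\zeta\rangle|\le C\norm\zeta_{C^{j_0}(\supp\psi)}$ for all $t>0$. As in \eqref{pairing},
\[
\langle\mathcal F^\circ(t),\zeta\rangle=\int_\Gamma\sigma^3\langle\mathcal F^\circ(t/\sigma^2),\psi\,\zeta(\sigma\,\cdot)\rangle\,d\sigma .
\]
If $|\nabla^j\zeta|\le C_j(1+|x|)^{-4-j}$, the integrand is $O(\min(\sigma^3,\sigma^{-1}))$. So $\langle\mathcal F^\circ(t),\zeta\rangle$ is bounded in $t$ and tends to $\langle F^\circ,\zeta\rangle$. We use this in two ways. Taking $\zeta=\nabla\PP\phi$, which is trace free, shows that $\PP\div\mathcal F(t)\to\PP\div F$ in $\mathcal D'(\R^3)$. Next let $x\in\overline O$, and take for $\zeta$ the kernel of $\PP\div$ centered at $x$, or one of its derivatives, cut off near $x$. Since $\mathcal F$ is supported in $E$, this shows that $\PP\div\mathcal F(t)$ is bounded in $C^1(\overline O)$ and converges uniformly on $O$.

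Finally, $|Y_k|\le Cg_k/|x|$, so $Y$ is bounded in $L^2_\loc(\R^3)$ and $Y(t)\to\curl A$ there by Lemma \ref{series}(i). Moreover $\norm{\nabla Y_k}_{L^2(O\times(0,\infty))}\lesssim C_k/N_k$, which is summable. Together with Lemma \ref{split}, this proves (iii).
\end{proof}

\section{Properties of the forced flow}\label{sec.forced}

We now correct $V+Z$ to an exact solution with force $f$. Let
\[
\GG H(t)=\int_0^te^{(t-t')\Delta}\PP\div H(t')\,dt' .
\]
The kernel of $e^{t\Delta}\PP\div$ is bounded by $C(|x|+\sqrt t)^{-4}$, and its gradient by $C(|x|+\sqrt t)^{-5}$ (see e.g.\ \cite{KNSS}). For $0<\gamma<3$,
\begin{equation}\label{duhamel}
|H|\le t^{-1}(1+r)^{-\gamma}\quad\Longrightarrow\quad|\GG H|\le C_\gamma t^{-1/2}(1+r)^{-\gamma}.
\end{equation}
To see this, rescale to $t=1$. Then $|H(x',t')|\le t'^{\,\gamma/2-1}(|x'|+\sqrt{t'})^{-\gamma}$, and
\[
\int(|x-x'|+\sqrt{1-t'})^{-4}(|x'|+\sqrt{t'})^{-\gamma}\,dx'\le C(1-t')^{-1/2}(1+|x|)^{-\gamma}.
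\]
(Split at $|x'|=|x|/2$ if $|x|>1$, and at $t'=1/2$ otherwise.) Under the same hypothesis, $\GG H$ satisfies a uniform H\"older estimate on $1\le t\le\la^2$.

Assume $N_1\ge e^{100M}$, and define
\[
\Phi(r)=\sum_k\exp\Big(-\frac{N_k^2}{8r^2}\Big),\qquad\omega=e^{M\Phi}.
\]
Since the $N_k$ are lacunary, $\Phi(r)=\#\{k:N_k\le r\}+O(1)$, and
\begin{equation}\label{Phi}
|\nabla_y^j\Phi|\le C(r+N_1)^{-j}\quad(j=1,2),\qquad b\le Ct^{-1/2}\min(1,r/N_1).
\end{equation}
Consequently $\omega$ increases to infinity and, for $r\le r'$,
\begin{equation}\label{omega}
\frac{\omega(r')}{\omega(r)}\le C_M\Big(\frac{r'}r\Big)^{1/100},\qquad\omega(r)\le C_M(1+r)^{1/100},\qquad\omega(N_k)\le C_Me^{Mk}.
\end{equation}
Expanding the square and using $\sum_{i\le k}N_i\le2N_k$, we get the key relation between $b$ and $\Phi$:
\begin{equation}\label{key}
b(x',t)^2\le Ct^{-1}r\Phi'(r)=-2C\,\partial_t\big[\Phi(|x|/\sqrt t)\big]\qquad\text{if }\tfrac12|x|\le|x'|\le2|x| .
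\end{equation}
The constants $C$ in \eqref{Phi} and \eqref{key} are absolute.

Let $\mathcal X_\gamma$ be the Banach space of continuous fields $z$ of degree $-1$ with
\[
\norm z_{\mathcal X_\gamma}=\sup\sqrt t\,(1+r)^\gamma\omega(r)|z|<\infty .
\]

\begin{lemma}\label{linear}
If $M$ is a sufficiently large absolute constant and $N_1\ge N_*(M)$, then $\mathcal Lz=\GG(V\otimes z+z\otimes V)$ has norm at most $\frac12$ on $\mathcal X_{2/3}$ and on $\mathcal X_{3/2}$.
\end{lemma}

\begin{proof}
Let $\gamma\in\{\frac23,\frac32\}$ and $\norm z_{\mathcal X_\gamma}=1$. All majorants below are invariant under every parabolic dilation, so we may take $t=1$. With $r'=|x'|/\sqrt{t'}$,
\[
|\mathcal Lz(x,1)|\le C\int_0^1\!\!\int\frac{b(x',t')\,t'^{-1/2}(1+r')^{-\gamma}\omega(r')^{-1}}{(|x-x'|+\sqrt{1-t'})^4}\,dx'\,dt' .
\]
By \eqref{Phi}, the numerator is at most $CN_1^{-1/2}t'^{-1}(1+r')^{1/2-\gamma}$. If $|x|\le1$, the proof of \eqref{duhamel} bounds the integral by $CN_1^{-1/2}$, which suffices.

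Let $|x|>1$. Where $|x-x'|>|x|/M$, the kernel is at most $C_M(|x|+|x'|)^{-4}$. By \eqref{omega}, this region contributes at most
\[
C_MN_1^{-1/2}|x|^{-1/2-\gamma}\le C_MN_1^{-1/2}|x|^{-\gamma}\omega(|x|)^{-1}.
\]

For the remaining region, put $\varphi(t')=\Phi(|x|/\sqrt{t'})$, a decreasing function. There \eqref{Phi} gives $M|\Phi(r')-\varphi(t')|\le C$. By \eqref{key}, the contribution is at most
\[
C|x|^{-\gamma}\int_0^1(1-t')^{-1/2}\,t'^{\,(\gamma-1)/2}\,|\varphi'|^{1/2}e^{-M\varphi}\,dt' ,
\]
with $C$ absolute. On $[1-M^{-1/2},1]$ we have $|\varphi'|\le C$, so this part of the integral is at most $CM^{-1/4}e^{-M\varphi(1)}$. By the Cauchy-Schwarz inequality, the rest is at most
\[
M^{1/4}\Big(\int_0^1t'^{\,\gamma-1}dt'\Big)^{1/2}\Big(\int_0^1|\varphi'|e^{-2M\varphi}dt'\Big)^{1/2}\le CM^{-1/4}e^{-M\varphi(1)}.
\]
Since $e^{M\varphi(1)}=\omega(|x|)$, we obtain $\norm{\mathcal L}\le CM^{-1/4}+C_MN_1^{-1/2}$.
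\end{proof}

We fix $M$ so that Lemma \ref{linear} holds and, in addition, $16\,t|V|^2\le Mr\Phi'(r)$. This is possible by \eqref{key}.

\begin{proposition}\label{forced}
If $\e$ is small and $N_1$ is large, there is a smooth solution $U=V+u$ of degree $-1$ of
\[
\partial_tU-\Delta U+U\cdot\nabla U+\nabla\pi_U=f,\qquad\div U=0,
\]
with $\norm u_{\mathcal X_{2/3}}\le C\e$ and $|U|\le C_0/\sqrt t$, where $C$ and $C_0$ are absolute. Its derivatives are bounded on $t\ge t_0$ for each $t_0>0$. The pressure $\pi_U$ is given by \eqref{pressure} with $U$ in place of $v$, and $U$ satisfies items 1 and 2 of Theorem \ref{main}. If $F\in L^1_\loc$, then $U\in L^2_\loc(\R^3\times[0,\infty))$.
\end{proposition}

\begin{proof}
By Proposition \ref{cascade}(i), \eqref{duhamel} and \eqref{omega}, we have $\norm{Z-\GG H}_{\mathcal X_{2/3}}\le C\e$, and $(u_1,u_2)\mapsto\GG(u_1\otimes u_2)$ is a bounded bilinear map on $\mathcal X_{2/3}$. By Lemma \ref{linear} and the contraction principle, the equation
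\[
u=Z-\GG H-\mathcal Lu-\GG(u\otimes u)
\]
has a solution with $\norm u_{\mathcal X_{2/3}}\le C\e$. Then $U=V+Z-\GG H'$, where
\[
H'=H+U\otimes U-V\otimes V,\qquad|H'|\le Ct^{-2/3}|x|^{-2/3}.
\]
By Proposition \ref{cascade}(ii), $U$ is a bounded mild solution with force $f$ on each half line $t\ge t_0$. Such solutions are smooth, with bounded derivatives at later times, and their pressure is the singular integral \eqref{pressure}; see \cite[\S4]{KNSS}. Since $|u|^2\le Ct^{-2/3}|x|^{-2/3}$, the last assertion follows from Proposition \ref{cascade}(iv).

For $\phi\in C_c^\infty(\R^3)$ and $t\le1$,
\[
|\langle\GG H'(t),\phi\rangle|\le C_\phi\int_0^t\!\!\int|H'|(1+|x|)^{-4}\le C_\phi t^{1/3}.
\]
So item 1 follows from Proposition \ref{cascade}(iii).

For item 2, let $O$ be an open neighborhood of $\Sigma\cap\Lambda$ with compact closure in $\R^3_*\setminus E$. On $O$ we have $H'=u\otimes u-\nabla Y$ and $|u|^2\le Ct^{-1/3}$. Hence $1_OH'\in L^2(\R^3\times(0,T))$. By the energy estimate for the Stokes system, $\GG(1_OH')$ lies in $C([0,T];L^2)\cap L^2(0,T;H^1)$ and vanishes at $t=0$. By the kernel bounds, $\GG(1_{O^c}H')$ and its gradient are $O(t^{1/3})$ on $\Sigma\cap\Lambda$. Together with Proposition \ref{cascade}(iii), this gives item 2 with $\Sigma\cap\Lambda$ in place of $\Sigma_R$.

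The part of $\Sigma_R\times(0,T)$ where $|x|\ge\sqrt t$ is covered by the sets $\la^j(\Sigma\cap\Lambda)\times(0,\la^{2j+2})$ with $\la^j\le R$. By scaling, the $j$-th set contributes $O(\la^j)$ to the squared norms, and this is summable. Where $|x|<\sqrt t$, we use $|U|\le Ct^{-1/2}$ and $|\nabla U|\le Ct^{-1}$. This region contributes $O(\sqrt t)$ to the energy at time $t$ and a finite amount to the dissipation. Item 2 follows by dominated convergence in $j$.
\end{proof}

\section{SS and DSS solutions with distributional data}\label{sec.final}

It remains to remove the force. We look for $v=U+w$, where $w$ is in the energy class and vanishes at $t=0$. In general $w$ is large.

\subsection{A weighted energy estimate}\label{sec.energy}

In this subsection we denote fields and their profiles in the variables \eqref{simvar} by the same letters, and $\iint$ is the integral over $\R^3\times(0,2\log\la)$ with respect to $dy\,ds$. Constants may depend on $\la$, but not on $L$, $\e$, $N_k$, or the index $n$ below. For $1\le L\le N_1$, define
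\[
\ell=(1+r^2/L^2)^{1/2},\qquad\rho=\omega\,\ell^{-1}(2-\ell^{-1/3}),\qquad\mu=\rho\,\ell^{-1/3},\qquad m=1+\frac{r\rho'}\rho .
\]
A computation gives
\[
m=\ell^{-2}+\frac{\ell^{-1/3}(1-\ell^{-2})}{3(2-\ell^{-1/3})}+Mr\Phi'\ \ge\ \tfrac16\ell^{-1/3}+Mr\Phi' .
\]
By the choice of $M$, and since $|u|^2\le C\e^2\ell^{-1/3}$, for small $\e$ we have
\begin{equation}\label{m}
|U|^2\le m/8,\qquad\mu\le6\rho m .
\end{equation}
By \eqref{Phi} and the bound $\rho\ge\ell^{-1}$, for $\kappa\in\{\rho,\mu\}$,
\begin{equation}\label{grad}
|\nabla\kappa|+|\Delta\kappa|\le\frac{C\rho}{L\ell},\qquad\frac\rho\ell\le\min(\mu,\mu^{3/2}),\qquad|\nabla\mu|\le\frac{C\mu}{L\ell}.
\end{equation}
By \eqref{omega}, each of the radial weights $\kappa=\mu$ and $\kappa=\mu^{3/2}$ satisfies
\[
C^{-1}(r'/r)^{-2}\le\kappa(r')/\kappa(r)\le C(r'/r)^{1/2}\qquad(r\le r').
\]
So both lie in $A_{3/2}\subset A_2\subset A_3$, with uniform constants.

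Let $\mathcal Z$ be the space of fields of degree $-1$ with $\norm w_{\mathcal Z}^3=\iint\mu^{3/2}|w|^3<\infty$. It contains $\mathcal X_{3/2}$. Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$, and set
\[
J_n\bar w=\PP\big(\chi(y/n)\,\eta_{1/n}*\bar w\big),
\]
where the mollification is in $(y,s)$. Then $\norm{J_n\bar w}_{\mathcal Z}\le C\norm{\bar w}_{\mathcal Z}$, and $J_n\bar w$ is smooth, divergence free and $O(|y|^{-3})$.

Let $f^n=\sum_{k\le n}f_k$. Given $\bar w\in\mathcal Z$, we consider the linear equation, written in the physical variables,
\begin{equation}\label{lin}
w+\GG\big(U\otimes w+w\otimes U+w\otimes J_n\bar w\big)=-\int_0^te^{(t-t')\Delta}f^n\,dt' .
\end{equation}
The field $f^n$ is a curl. It is the divergence of an antisymmetric tensor bounded by a multiple of $t^{-1}(1+r)^{-2}$. So the right side of \eqref{lin} lies in $\mathcal X_{3/2}$. By Lemma \ref{series}(i), the number
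\[
\alpha_0=\sum_ke^{Mk}\norm{g_k}_{L^2(\Lambda)}^2
\]
is finite, and it does not depend on $L$, $\e$ or the $N_k$.

\begin{lemma}\label{energy}
There are constants $L_0$ and $C_1$ such that, if $L\ge L_0$, every solution $w\in\mathcal X_{3/2}$ of \eqref{lin} satisfies
\[
\mathcal E(w):=\sup_s\int\mu|w|^2\,dy+\iint\rho\big(|\nabla w|^2+m|w|^2\big)+\norm w_{\mathcal Z}^2\le C_1\Big(L\alpha_0+\frac{\norm{\bar w}_{\mathcal Z}}L\norm w_{\mathcal Z}^2\Big).
\]
If the right side of \eqref{lin} is replaced by $0$, this holds with $\alpha_0$ replaced by $0$.
\end{lemma}

\begin{proof}
The solution is divergence free, and it is smooth because the coefficients are. Its profile solves
\[
\partial_sw-\Delta w-\tfrac12w-\tfrac12y\cdot\nabla w+(U+J_n\bar w)\cdot\nabla w+w\cdot\nabla U+\nabla q=-f^n,
\]
where $q=q_1+q_2$ with $q_1=2\RR_i\RR_j(U_iw_j)$ and $q_2=\RR_i\RR_j(w_i(J_n\bar w)_j)$. Since $U$ is bounded, the weighted bounds for the Riesz transforms give
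\begin{equation}\label{q}
\iint\mu|q_1|^2\le C\iint\mu|w|^2,\qquad\Big(\iint\mu^{3/2}|q_2|^{3/2}\Big)^{2/3}\le C\norm{\bar w}_{\mathcal Z}\norm w_{\mathcal Z}.
\end{equation}

We test with $2\kappa w$, where $\kappa\in\{\rho,\mu\}$, and move the derivative off $U$ in $w\cdot\nabla U$. This gives
\begin{equation}\label{identity}
\frac d{ds}\int\kappa|w|^2+\int\kappa|\nabla w|^2+\frac12\int(\kappa+y\cdot\nabla\kappa)|w|^2\le\int\kappa\big(|U|^2|w|^2+2|f^n||w|\big)+\int I_\kappa,
\end{equation}
where
\[
I_\kappa=|\Delta\kappa||w|^2+\big(3|U||w|^2+|J_n\bar w||w|^2+2|q||w|\big)|\nabla\kappa| .
\]
To justify this, insert a cutoff $\chi(y/R)$ and let $R\to\infty$. The errors vanish by \eqref{q} and because $\rho|w|^2=O(r^{-4})$. By \eqref{grad} and \eqref{q},
\begin{equation}\label{flux}
\iint I_\kappa\le\frac CL\Big(\iint\mu|w|^2+\norm{\bar w}_{\mathcal Z}\norm w_{\mathcal Z}^2\Big).
\end{equation}

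Next we estimate the force. Let $\gamma_k(r)=(N_k/r)^2\exp(-N_k^2/8r^2)$, so that $\sum_k\gamma_k=4r\Phi'\le Cm$. From the definition of $f_k$, its profile is bounded by $Cr^{-1}g_k(e^{s/2}y)\gamma_k(r)$. The Cauchy-Schwarz inequality gives
\[
|f^n|^2/m\le Cr^{-2}\sum_kg_k(e^{s/2}y)^2\gamma_k(r).
\]
For each $r$, the integral of $g_k(e^{s/2}y)^2$ over the direction of $y$ and one period in $s$ is at most $2\norm{g_k}^2_{L^2(\Lambda)}$. Using $\rho\le2L\omega/r$ and \eqref{omega}, we get
\begin{equation}\label{force}
\iint\frac{\rho|f^n|^2}m\le CL\sum_k\norm{g_k}_{L^2(\Lambda)}^2\int_0^\infty\omega\gamma_k\frac{dr}r\le CL\alpha_0 .
\end{equation}

Take $\kappa=\rho$ in \eqref{identity} and integrate over a period. We have $\rho+y\cdot\nabla\rho=\rho m$ and $2|f^n||w|\le m|w|^2/8+8|f^n|^2/m$. For large $L$, \eqref{m}, \eqref{flux} and \eqref{force} then give the claimed bound for $\iint\rho(|\nabla w|^2+m|w|^2)$.

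Now take $\kappa=\mu$, and integrate from a time at which $\int\mu|w|^2$ is at most its mean. Since $|\mu+y\cdot\nabla\mu|\le C\mu$ and $\mu\le\rho$, we obtain the same bound for $\sup_s\int\mu|w|^2$. Finally, the embedding $L^\infty_sL^2_y\cap L^2_sH^1_y\subset L^3_{y,s}$, applied to $\mu^{1/2}w$, bounds $\norm w_{\mathcal Z}^2$.
\end{proof}

\subsection{Removing the force}

We now fix $L=\max(1,L_0,8C_1^3\alpha_0)$, and then take $\e$ small and $N_1\ge L$ large. From here on, constants may depend on these choices, but not on $n$.

\begin{proposition}\label{remove}
There is a field $w\in\mathcal Z$ such that $v=U+w$, with the pressure \eqref{pressure}, is a suitable weak solution of \eqref{NSE}. For all $R,T>0$, we have $w\in L^\infty(0,T;L^2(B_R))\cap L^2(0,T;H^1(B_R))$ and $\norm{w(t)}_{L^2(B_R)}\to0$ as $t\to0^+$.
\end{proposition}

\begin{proof}
\emph{Step 1: Approximate solutions.} Let $\mathcal K$ be the closed ball of radius $L/(2C_1)$ in $\mathcal Z$, and let $\bar w\in\mathcal K$. The left side of \eqref{lin} is $(I+\mathcal L+\mathcal T_{\bar w})w$, where
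\[
\mathcal T_{\bar w}w=\GG(u\otimes w+w\otimes u+w\otimes J_n\bar w).
\]
By \eqref{duhamel} with $\gamma=\frac32+\frac23$, the operator $\mathcal T_{\bar w}$ improves decay. By the Arzel\`a-Ascoli theorem it is compact on $\mathcal X_{3/2}$. The operator $I+\mathcal L$ is invertible by Lemma \ref{linear}, and $I+\mathcal L+\mathcal T_{\bar w}$ is injective by Lemma \ref{energy}. By the Fredholm alternative, \eqref{lin} has a unique solution $w=\mathcal S\bar w$. Lemma \ref{energy} gives
\[
\mathcal E(w)\le2C_1L\alpha_0\le(L/2C_1)^2,
\]
so $\mathcal S$ maps $\mathcal K$ to itself.

If $\bar w_i\to\bar w$ weakly in $\mathcal Z$, then the profiles satisfy $(1+r)J_n\bar w_i\to(1+r)J_n\bar w$ uniformly. So $\mathcal T_{\bar w_i}\to\mathcal T_{\bar w}$ in operator norm, and $\mathcal S\bar w_i\to\mathcal S\bar w$ in $\mathcal X_{3/2}$. Since $\mathcal K$ is weakly compact, $\mathcal S$ is continuous and compact. Schauder's theorem gives a fixed point $w_n$, with $\mathcal E(w_n)\le C$. Let $q_n$ be its pressure.

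\emph{Step 2: Estimates near $t=0$.} In the physical variables, let
\[
\Xi_n=|\nabla w_n|^2+|U|^2|w_n|^2+|f^n||w_n|+\frac{|w_n|^2}{(|x|+\sqrt t)^2}+\frac{(|U|+|J_nw_n|)|w_n|^2+|q_n||w_n|}{|x|+\sqrt t}.
\]
This has degree $-4$. Since $1+r\ge\ell$, the bounds \eqref{m}, \eqref{grad}, \eqref{q} and \eqref{force} show that its profile $\tilde\Xi_n$ satisfies $\iint\rho\,\tilde\Xi_n\le C$. Changing variables and summing a geometric series over the periods,
\begin{equation}\label{physical}
\int_0^T\!\!\int_{B_R}\Xi_n\,dx\,dt\le C\iint\min(\sqrt T,R/r)\,\tilde\Xi_n\le C\sup_r\frac{\min(\sqrt T,R/r)}{\rho(r)} .
\end{equation}
The last quantity is finite. It tends to $0$ as $T\to0$, because $r\rho(r)\to\infty$ as $r\to\infty$.

Since $w_n\in\mathcal X_{3/2}$, we have $w_n(t)\to0$ in $L^2_\loc$ as $t\to0$. Testing the equation for $w_n$ with $\chi(x/R)^2w_n$ gives, for $T\le T_0$,
\begin{equation}\label{initial}
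\sup_{0<t\le T}\int_{B_R}|w_n(t)|^2\,dx+\int_0^T\!\!\int_{B_R}|\nabla w_n|^2\,dx\,dt\le C(R,T_0)\int_0^T\!\!\int_{B_{2R}}\Xi_n\,dx\,dt .
\end{equation}

\emph{Step 3: The limit.} Locally in $t>0$, the sequence $w_n$ is bounded in $L^\infty L^2\cap L^2H^1$, $q_n$ is bounded in $L^{3/2}$, and $\partial_tw_n$ is bounded in $L^{3/2}W^{-1,3/2}$. By the Aubin-Lions lemma, a subsequence converges to some $w\in\mathcal Z$ strongly in $L^3_\loc$, and weakly in $L^2_\loc(\R^3)$ at each $t>0$. By \eqref{physical} and \eqref{initial}, $w$ has the stated behavior up to $t=0$.

We claim that $J_nw_n\to w$ in $L^3_\loc$ as well. In similarity variables, $J_nw_n-\eta_{1/n}*w_n$ is harmonic in $|y|<n$, because $\div w_n=0$. As $\mu^{3/2}\ge(1+r)^{-2}$, its $L^3$ norm over $B_n$ and one period is $O(n^{2/3})$. By the mean value property it is $O(n^{-1/3})$ in $L^3_\loc$. This proves the claim.

It follows that the tensors defining $q_n$ converge weakly in the weighted spaces of \eqref{q}. So $q_n$ converges weakly in $L^{3/2}_\loc$ to
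\[
q=\RR_i\RR_j(2U_iw_j+w_iw_j).
\]
The smooth field $v_n=U+w_n$ solves
\[
\partial_tv_n-\Delta v_n+(U+J_nw_n)\cdot\nabla v_n+\nabla(\pi_U+q_n)=f-f^n-(w_n-J_nw_n)\cdot\nabla U,
\]
and the right side tends to $0$ in $L^3_\loc(\R^3\times(0,\infty))$. We pass to the limit in this equation and in its local energy equality, using lower semicontinuity for the dissipation. This shows that $(v,\pi_U+q)$ is a suitable weak solution of \eqref{NSE}.

Finally, $\pi_U+q$ differs from \eqref{pressure} by $\int_{|x'|>\sqrt t}K_{ij}(2U_iw_j+w_iw_j)\,dx'$. This function of $t$ is locally bounded, because $\sup_s\int\mu|w|^2<\infty$ and $\mu\ge(1+r)^{-4/3}$. Subtracting it changes neither the equation nor the local energy inequality.
\end{proof}

\subsection{Construction of the solutions}

\begin{proof}[Proof of Theorem \ref{main}]
If $\Sigma\ne\emptyset$, let $v=U+w$ be given by Propositions \ref{forced} and \ref{remove}. If $\Sigma=\emptyset$, then $A=0$ and $f=0$, and we take $v=U$. In both cases $v$ is suitable, has degree $-1$, and satisfies items 1 and 2 and formula \eqref{pressure}.

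Suppose $\Sigma=\R^3_*$. Then $E=\emptyset$ and $V=0$, so the profile of $v=u+w$ lies in $L^3((1+r)^{-2}dy\,ds)$ over a period. The weight is in $A_{3/2}$. Hence $\pi=\RR_i\RR_j(v_iv_j)$ is defined, and its profile $\tilde\pi$ lies in $L^{3/2}((1+r)^{-2}dy\,ds)$. This $\pi$ differs from \eqref{pressure} by a function of $t$. As in \eqref{physical},
\[
\int_0^T\!\!\int_{B_R}|\pi|^{3/2}\,dx\,dt\le C\iint\min(T,R^2/r^2)|\tilde\pi|^{3/2}<\infty .
\]
This completes item 3.

Suppose $\Sigma=\emptyset$. Smoothness and the bound $C_0/\sqrt t$ are part of Proposition \ref{forced}. To get infinitely many solutions, repeat the construction with $\e\to0$ and $N_1\to\infty$. By \eqref{Phi}, $|v|\le Ct^{-1/2}(r/N_1+\e)$. So these solutions tend to $0$ locally uniformly in $t>0$, and it suffices to show that they are eventually non-zero.

The amplitude $a_1$ does not depend on $\e$ or $N_1$, and it is not identically zero. Fix a small ball whose closure lies in $\{a_1\ne0\}$, and take $t=N_1^{-2}$. Since $\Theta'''(\cdot,\tau)\not\equiv0$ for every $\tau$, \eqref{leading} shows that the supremum of $|W_1|$ over the ball is at least $cN_1$ for large $N_1$. On the same ball, $|u|\le C\e N_1$, and $\sum_{k\ge2}|W_k|=o(1)$ because $N_2\ge N_1^2$. Hence $v\ne0$. This proves item 4.
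\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
Assume (a). By Lemma \ref{split} we may take $F\in L^1_\loc$. Then $v\in L^2_\loc(\R^3\times[0,\infty))$ by Propositions \ref{forced} and \ref{remove}. Integrating the equation from $t_0$ and letting $t_0\to0$, item 1 of Theorem \ref{main} gives \eqref{weak}. Thus (a) implies (c). Clearly (c) implies (b).

Assume (b). Let $\eta$ be an even mollifier, and let $\chi_0\in C_c^\infty([0,1))$ equal $1$ near $0$. For $\phi\in C_c^\infty(\R^3)$, the field $\tilde\phi(t)=\chi_0(t)\,\eta_{\sqrt t}*\phi$ is even in $\sqrt t$, hence smooth up to $t=0$. It satisfies
\[
(\partial_t+\Delta)\tilde\phi=\chi_0'\,\eta_{\sqrt t}*\phi+\chi_0\,t^{-1/2}k^j_{\sqrt t}*\partial_j\phi,\qquad k^j=\partial_j\eta-\tfrac12x_j\eta .
\]
Each $k^j$ has mean zero. So Plancherel's theorem gives $\norm{(\partial_t+\Delta)\tilde\phi}_{L^2(\R^3\times(0,1))}\le C\norm\phi_{H^1}$. Therefore
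\[
\langle X,\phi\rangle=-\int_0^1\!\!\int v\cdot(\partial_t+\Delta)\tilde\phi\,dx\,dt
\]
defines an element $X$ of $H^{-1}_\loc$. The tensor $F=\int_0^1\chi_0\,\eta_{\sqrt t}*(v\otimes v)\,dt$ is symmetric and lies in $L^1_\loc$. By \eqref{weak} with the test field $\tilde\phi$, the distribution $v_0-X-\div F$ annihilates all divergence free $\phi$, so it is a gradient. Applying the identity \eqref{korn} to $X$ gives (a).
\end{proof}

\end{document}
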